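\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{ithm}[subsection]{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{para}[equation]{\bf}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}\newcommand{\Gm}{\mathbb G_{\rm m}}
\newcommand{\Gg}{\mathcal G}\newcommand{\Ll}{\mathcal L}\newcommand{\Oo}{\mathcal O}
\newcommand{\B}{\mathcal B}\newcommand{\T}{\mathcal T}\newcommand{\fa}{\mathfrak a}
\newcommand{\SSh}{\mathscr S}\newcommand{\eK}{\mathsf K}
\newcommand{\Mloc}{{\rm M}^{\rm loc}}\newcommand{\Mbar}{\overline{\rm M}{}^{\rm loc}}
\newcommand{\pf}{{\rm perf}}\newcommand{\Tr}{{\rm Tr}}\newcommand{\Frob}{{\rm Frob}}
\newcommand{\Def}{{\rm Def}}\newcommand{\Sh}{{\rm Sh}}
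\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Spa}{Spa}

\begin{document}

\title[Local models beyond parahoric level]{Local models of Shimura varieties beyond parahoric level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct group theoretic local models for Shimura varieties whose level at $p$ is an arbitrary open subgroup of a hyperspecial subgroup. They control the special fibre of the integral model up to perfection, and they compute its nearby cycles. We obtain the optimal bound for the ramification of the nearby cycles at level $\Gamma(p^n)$. At level $\Gamma(p)$, and at every level containing it, we identify the nearby cycles with the cohomology of Deligne--Lusztig varieties, and we prove the formula of Haines and Kottwitz for the semi-simple trace of Frobenius.
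\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper describes, in terms of group theory, the bad reduction of Shimura varieties whose level at $p$ need not be parahoric.

For parahoric level, such a description is the main theorem of Kisin and Pappas \cite{KP}, corrected and extended in \cite{KPZ}: if $p>2$, a Shimura variety of abelian type has an integral model which is \'etale locally isomorphic to a local model. Kisin and Pappas deduce that inertia acts unipotently on the nearby cycles, and that the trace of Frobenius is given by a formula of Kottwitz (see also \cite{HRi}). Beyond the parahoric case, local models have been studied at level $\Gamma_1(p)$, which is a tame covering of a parahoric level \cite{HRa, HLS, PR2}. For the wildly ramified levels, beginning with $\Gamma(p)$, the complete results known to us are in the Lubin--Tate case \cite{Yo, Sc1, Sc2}. For general groups, Takaya \cite{Ta} found affinoids at level $\Gamma(p)$ whose reductions are Deligne--Lusztig varieties.

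We remove the parahoric hypothesis when the level is contained in a hyperspecial subgroup. The price is that special fibres are compared only up to perfection.

Let $p$ be any prime, $(G,X)$ a Shimura datum, and $\Gg$ a reductive model of $G$ over $\Z_p$. We assume that the centre of $G$ has the same rank over $\Q$ and $\mathbb R$.\footnote{Otherwise one replaces $\Gg$ by its quotient $\Gg^c$ throughout, and considers levels pulled back from $\Gg^c(\Z_p)$.} Fix a sufficiently small $\eK^p\subset G(\A_f^p)$, and let $E$ be the completion of the reflex field at a prime over $p$. Let $\SSh$ be an $\Oo_E$-scheme which is an integral canonical model of $\Sh_{\Gg(\Z_p)\eK^p}(G,X)$ in the sense of \cite{MY}. By \emph{loc.\ cit.}, such a model exists for every $p$ if $(G,X)$ is of abelian type, and for all large $p$ in general.

Let $\eK\subset\Gg(\Z_p)$ be \emph{any} open subgroup. Choose $n\geq1$ such that $\eK$ contains the kernel $\eK(p^n)$ of reduction modulo $p^n$, and let $\bar\eK=\eK/\eK(p^n)$. We denote by $\SSh_\eK$ the normalization of $\SSh$ in $\Sh_{\eK\eK^p}(G,X)$, and by $R\Psi^{\SSh_\eK}$ its complex of nearby cycles with coefficients in $\bar\Q_\ell$, $\ell\neq p$. Let $k$ be an algebraic closure of the residue field $\kappa_E$ of $E$.

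Over the Witt vectors of a perfect $\SSh_{\kappa_E}$-algebra, the model $\SSh$ provides a $\Gg$-torsor with a Frobenius. \'Etale locally, this has a basis in which the Frobenius is $g\mu(p)$, with $g$ a point of $\Gg$ and $\mu$ a fixed conjugate of $\mu_h^{-1}$. We call such a basis \emph{normal}, with \emph{matrix} $g$.

Write $L^nY$ for the Greenberg transform $R\mapsto Y(W_n(R))$ of a smooth affine $\Z_p$-scheme $Y$, and $\varphi$ for its Frobenius. We define the \emph{local model} $\Mloc_\eK$ as the normalization of $L^n\A^1\times L^n\Gg$ in the finite \'etale covering
\[
\{(\xi,g,h\bar\eK)\ :\ h\varphi(h)^{-1}=g\mu(\xi)\}\longrightarrow L^n\Gm\times L^n\Gg .
\]
It is a normal affine $\kappa_E$-scheme of finite type. Let $\Mbar_\eK$ be its fibre over $\xi=p$, and let $\Ll$ be the direct image of the constant sheaf under the covering.

\begin{ithm}\label{thmA}
{\rm (1)} Let $S$ be a smooth affine scheme over $\SSh_k$, with a normal basis over $S^\pf$, and let $g:S^\pf\to L^n\Gg$ be its matrix. There is a canonical isomorphism
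\[
(S\times_{\SSh}\SSh_\eK)^\pf\ \cong\ (S^\pf\times_{L^n\Gg}\Mbar_\eK)^\pf .
\]
In particular, there is a diagram of perfectly smooth morphisms
\[
(\SSh_{\eK,k})^\pf\longleftarrow\widetilde S_\eK\longrightarrow(\Mbar_{\eK,k})^\pf
\]
in which the left arrow is surjective.

{\rm (2)} Let $x\in\SSh(k)$ have matrix $g$. Restrict $\Ll$ to $\Gm\times L^n\Gg$ by setting $\xi=p-[u]$, and form its nearby cycles at $u=0$. Then
\[
\bigoplus\nolimits_{x'\mapsto x}R\Psi^{\SSh_\eK}_{x'}\ \cong\ R\Psi(\Ll)_g .
\]
\end{ithm}

The semi-simple traces of Frobenius on the two sides also agree; see (\ref{sstrace}). In place of the unipotence of inertia at parahoric level, we have the following.

\begin{ithm}\label{thmB}
For $s>n-1$, the ramification group $I_E^s$ in the upper numbering acts trivially on the stalks of the sheaves $R^i\Psi^{\SSh_\eK}$.
\end{ithm}

The Galois action on the components of the modular curve of level $p^n$ shows that this bound is optimal.

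When $n=1$, the local models can be analyzed explicitly. This case includes the levels $\Gamma(p)$ and $\Gamma_1(p)$, and the preimage of any other subgroup of $\Gg(\F_p)$. Let $\bar G=\Gg_{\F_p}$, let $T$ be a maximal torus through which $\mu$ factors, and let $U^-$ be the unipotent subgroup on which $\mu$ has weight $-1$.

\begin{ithm}\label{thmC}
Suppose $\eK\supset\eK(p)$. Every $x\in\SSh(k)$ has a matrix whose reduction $g$ normalizes $T$. Set $Y_g=\{h\in\bar G_k: h\varphi(h)^{-1}\in gU^-\}$.
\begin{enumerate}
\item The product of $Y_g$ with an affine space is a parabolic Deligne--Lusztig variety.
\item At the points over $(0,g)$, the local model is equivalent, by smooth maps and universal homeomorphisms, to a union of weighted cones at their vertices. The fibre of this union over $\xi=1$ is $Y_g/\bar\eK$.
\item We have $\bigoplus_{x'\mapsto x}R\Psi^{\SSh_\eK}_{x'}\cong R\Gamma(Y_g/\bar\eK,\bar\Q_\ell)$.
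\end{enumerate}
\end{ithm}

Now let $\F_q\supset\kappa_E$, $\Oo=W(\F_q)$ and $F=\Oo[1/p]$. Let $z_\mu$ be the element of the Bernstein centre of $G(F)$ which appears in the test function conjecture of Haines and Kottwitz \cite[\S6]{Ha}. We define it in \ref{defz}, using the Langlands parameters of \cite{FS}. For $\eK\supset\eK(p)$ and $g\in\bar G(\F_q)$, let $f_\eK(g)$ be the number of $\F_q$-points $h\bar\eK$ of $\bar G/\bar\eK$ with $h\varphi(h)^{-1}=g$. We regard $f_\eK$ as a function on $G(F)$ supported on $\Gg(\Oo)$.

\begin{ithm}\label{thmD}
Suppose $\eK\supset\eK(p)$. Let $x\in\SSh(\F_q)$ have matrix $g\in\Gg(\Oo)$, and set $\delta=g\mu(p)$. Then
\[
\sum_{x'\in\SSh_\eK(\F_q),\ x'\mapsto x}\Tr^{ss}(\Frob_{x'},R\Psi^{\SSh_\eK}_{x'})=(z_\mu*f_\eK)(\delta).
\]
If $\bar\eK=H(\F_p)$ for a smooth connected subgroup $H\subset\bar G$, and $\eK_F\subset\Gg(\Oo)$ is the preimage of $H(\F_q)$, then the right side equals
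\[
\sum_{c\in\Gg(\Oo)/\eK_F}(z_\mu*1_{\eK_F})(c^{-1}\delta\varphi(c)).
\]
\end{ithm}

Thus the test function at level $\eK$ is $z_\mu*1_{\eK_F}$, as predicted in \cite{Ha}. When $H$ is parabolic, $\eK$ is parahoric, and this is the formula of \cite{KP} summed over the fibres of the map from the parahoric model to $\SSh$.

These results leave three natural questions open. We do not know whether the perfections in Theorem \ref{thmA} can be omitted. We do not treat levels which lie in no hyperspecial subgroup. Finally, for $n\geq2$ we reduce the trace of Frobenius to the local model, but do not express it in terms of $z_\mu$.

We now describe the proofs. In \S1 we show that $z_\mu*f_\eK$ is determined by its sums over cosets of $U^-(\F_q)$. This uses only formal properties of Langlands parameters, and a theorem of Howlett and Lehrer.

In \S2 we study the local models for $n=1$. The main observation is that the slice $g\mu(u)U^-$ has a contracting action of $\Gm$ which lifts to the Lang covering. This computes the nearby cycles, and shows that their traces have the same sums over cosets of $U^-(\F_q)$ as $z_\mu*f_\eK$. The use of such Radon transforms is suggested by \cite{BK, CY}.

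In \S3 we connect a deformation space in mixed characteristic with a tube in the local model, by a correspondence with acyclic fibres. This is a truncated form of a correspondence of Gleason \cite{Gl}, in which we also allow the generator $\xi$ of the ideal of the untilt to vary. Over function fields, level structures were described through the Lang isogeny and truncated shtukas in \cite{La, GL}, and our definition of $\Mloc_\eK$ is modelled on these works. In \S4 we deduce the four theorems.

\section{The Bernstein centre and minuscule cocharacters}

\subsection{Notation}

\begin{para}\label{notation}
Let $\Gg$ be a reductive group over $\Z_p$, with fibres $G$ and $\bar G$. Fix a maximal torus $T$ and a Borel subgroup containing it, both over $\Z_p$. For a cocharacter $\lambda$ of $T$, we write $P^\pm_\lambda=M_\lambda U_\lambda^\pm$, where $M_\lambda$ is the centralizer of $\lambda$, and $\lambda$ has positive weights on $U^+_\lambda$ and negative weights on $U_\lambda^-$.

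Fix a dominant minuscule cocharacter $\mu$, defined over $W(\kappa_E)$. We drop the subscript when $\lambda=\mu$, and set $d=\dim U^-$. The group $U^-$ is a vector group. Root coordinates give an isomorphism $\exp:\mathfrak u^-\to U^-$ from its Lie algebra, and $\mu(a)\exp(\eta)\mu(a)^{-1}=\exp(a^{-1}\eta)$. For $b\in P^+$, the map $a\mapsto\mu(a)b\mu(a)^{-1}$ extends to $\A^1$, and its value at $0$ is the Levi component of $b$.

We keep the notation $\F_q$, $\Oo$, $F$ of the introduction, and write $K=\Gg(\Oo)$. Functions take values in $\bar\Q_\ell$.
\end{para}

\begin{lemma}\label{HL}
Let $\lambda$ be defined over $\Oo$, and let $\psi$ be a function on $\bar G(\F_q)$ which is left invariant under $U^+_\lambda(\F_q)$. If $\sum_{y\in U_\lambda^-(\F_q)}\psi(yg)=0$ for all $g$, then $\psi=0$.
\end{lemma}

\begin{proof}
This is the theorem of Howlett and Lehrer \cite{HL}: in any representation of $\bar G(\F_q)$, averaging over $U^-_\lambda(\F_q)$ maps the $U^+_\lambda(\F_q)$-invariants isomorphically to the $U^-_\lambda(\F_q)$-invariants.
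\end{proof}

\subsection{The test function}

\begin{para}\label{defz}
Let $\phi_\pi$ be the semi-simple parameter which \cite{FS} attaches to an irreducible smooth representation $\pi$. Traces of $\phi_\pi$ are regular functions on the Bernstein variety. By \cite[Thm.~I.9.6]{FS}, the construction is compatible with normalized parabolic induction, central characters, twisting, and homomorphisms which induce an isomorphism of adjoint groups. We normalize it so that geometric Frobenius elements correspond to uniformizers.

Let $r_\mu$ be the representation of ${}^LG_F$ of highest weight $\mu$, with the Weil group acting trivially on the highest weight line. Then $z_\mu$ is the element of the Bernstein centre of $G(F)$ which acts on $\pi$ by
\[
q^{d/2}\,\Tr\big(\Frob,(r_\mu\circ\phi_\pi)^{I_F}\big).
\]

For a dominant $\lambda$ defined over $\Oo$, and $\psi\in C_c^\infty(G(F))$, set
\[
\psi^\lambda(m)=\int_{U_\lambda^-(F)}\psi(my)\,dy,\qquad m\in M_\lambda(F).
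\]
Here and below, $U^-_\lambda(\Oo)$ and $\Oo^\times$ have volume $1$.
\end{para}

\begin{lemma}\label{constterm}
Suppose that $\psi$ is supported on $K$. Then $(z_\mu*\psi)^\lambda(\lambda(p))=0$ if $\lambda\neq\mu$, and
\[
(z_\mu*\psi)^\mu(\mu(p))=\int_{\Oo^\times}\psi^\mu(\mu(a))\,da .
\]
\end{lemma}

\begin{proof}
Let $z'$ be the element of the Bernstein centre of $M_\lambda(F)$ which acts on an irreducible $\rho$ by the scalar by which $z_\mu$ acts on its unnormalized induction along $P_\lambda^-$. The representation $C_c^\infty(G(F)/U_\lambda^-(F))$ is induced from $C_c^\infty(M_\lambda(F))$, so
$(z_\mu*\psi)^\lambda=z'*\psi^\lambda$. Note that $\psi^\lambda$ is supported on $M_\lambda(\Oo)$.

By compatibility with induction, $z'(\rho)$ is $q^{d/2}$ times the trace of Frobenius on the inertia invariants of $r_\mu\circ\phi_{\rho\otimes\Delta^{-1/2}}$, where $\Delta$ is the modulus character of $P_\lambda^-$. Decompose $r_\mu$ into eigenspaces for the centre of $\widehat M_\lambda$. These are indexed by the images $\nu\in\pi_1(M_\lambda)$ of the Weyl conjugates of $\mu$, and only those fixed by Frobenius contribute to the trace. This gives $z'=\sum_\nu z'_\nu$.

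Let $\kappa:M_\lambda(F)\to\pi_1(M_\lambda)$ be the Kottwitz homomorphism, and $\chi$ a character of its image. Twisting $\rho$ by $\chi\circ\kappa$ multiplies $z'_\nu(\rho)$ by $\chi(\nu)$; this is compatibility with twisting, applied to an unramified $z$-extension of $M_\lambda$. Hence $z'_\nu$ is supported on $\kappa^{-1}(\nu)$.

Thus only the term with $\nu$ the class of $\lambda$ contributes to $(z'*\psi^\lambda)(\lambda(p))$. Each class in $\pi_1(M_\lambda)$ contains a unique $M_\lambda$-conjugacy class of minuscule cocharacters, and $\lambda$ is central in $M_\lambda$. So a weight of $r_\mu$ in the class of $\lambda$ is equal to $\lambda$. As $\lambda$ is dominant, this proves the first claim.

For $\lambda=\mu$, it shows that the relevant eigenspace is the highest weight line, which is dual to the central cocharacter $\mu$ of $M$. Let $\omega$ be the central character of $\rho$. Since $\Delta(\mu(p))=q^d$, compatibility with central characters shows that $z'_\mu(\rho)$ is $\omega(\mu(p))$ if $\omega\circ\mu$ is unramified, and $0$ otherwise. So $z'_\mu$ is the average of the translations by $\mu(pa)$, $a\in\Oo^\times$. The second claim follows.
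\end{proof}

\begin{prop}\label{characterize}
Let $f$ be a function on $\bar G(\F_q)$, regarded as a function on $G(F)$ supported on $K$. Then $z_\mu*f$ is supported on $K\mu(p)K$. The formula $\phi(g_1,g_2)=(z_\mu*f)(g_1\mu(p)g_2)$ defines a function on $\bar G(\F_q)^2$, and it is the only one such that
\begin{enumerate}
\item $\phi(g_1,bg_2)=\phi(g_1,g_2)$ for $b\in U^+(\F_q)$;
\item for all $g_1,g_2$,
\[
\sum_{y\in U^-(\F_q)}\phi(g_1,yg_2)=\frac1{q-1}\sum_{a\in\F_q^\times}\ \sum_{y\in U^-(\F_q)}f(g_1\mu(a)yg_2).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Convolution by $z_\mu$ commutes with left and right translations. So $z_\mu*f$ is bi-invariant under the kernel of $K\to\bar G(\F_q)$. For each dominant $\lambda$ over $\Oo$ we therefore get a function $\phi_\lambda(g_1,g_2)=(z_\mu*f)(g_1\lambda(p)g_2)$ on $\bar G(\F_q)^2$. It is left invariant under $U_\lambda^+(\F_q)$ in the second variable.

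Suppose that $y\in U^-_\lambda(F)$ and $\lambda(p)y\in K\lambda'(p)K$, with $\lambda'$ dominant. Then $\lambda\leq\lambda'$ by \cite[4.4.4]{BT}. If equality holds, then $y\in U_\lambda^-(\Oo)$. To see this, embed $P_\lambda^+\backslash\Gg$ in a projective space by a linear form $l$ on a representation of $\Gg$, namely the projection to the line of lowest $\lambda$-weight. Since $\lambda(p)y$ and $\lambda(p)$ have the same operator norm, $l\circ y$ is integral. It agrees with $l$ on that line, so it defines an $\Oo$-point of the big cell.

Now let $\lambda$ be such that $\phi_{\lambda'}=0$ for all $\lambda'>\lambda$. For $g_1,g_2\in K$ set $\psi(h)=f(g_1hg_2)$. By the previous paragraph,
\begin{equation}\label{radon}
\sum_{y\in U^-_\lambda(\F_q)}\phi_\lambda(g_1,yg_2)=|U_\lambda^-(\F_q)|\cdot(z_\mu*\psi)^\lambda(\lambda(p)).
\end{equation}
If $\lambda\neq\mu$, Lemmas \ref{constterm} and \ref{HL} give $\phi_\lambda=0$. So $\mu$ is the only possible maximal element of the finite set $\{\lambda:\phi_\lambda\neq0\}$. As $\mu$ is minuscule, this proves the claim about the support. Then (\ref{radon}) holds for $\lambda=\mu$, and gives (2) by Lemma \ref{constterm}. Uniqueness follows from Lemma \ref{HL}.
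\end{proof}

\section{Local models}

\subsection{The local models}

\begin{para}\label{coverings}
Fix $n\geq1$ and a subgroup $\bar\eK\subset\Gg(\Z/p^n)$. The Lang isogeny $h\mapsto h\varphi(h)^{-1}$ induces a finite \'etale covering $L^n\Gg/\bar\eK\to L^n\Gg$. Given a map $\Phi:Y\to L^n\Gg$, we call the pullback to $Y$ the covering \emph{defined by} $\Phi$, and we write $\Ll$ for the direct image of the constant sheaf under it. For $c:Y\to L^n\Gg$, the maps $\Phi$ and $c^{-1}\Phi\varphi(c)$ define isomorphic coverings, by $h\mapsto c^{-1}h$.

Statements about cohomology will be proved with coefficients $\Z/\ell^r$. Those with coefficients $\bar\Q_\ell$ follow by passing to the limit.

Set $\B=L^n\A^1\times L^n\Gg$, over $\kappa_E$, with coordinates $(\xi,g)$. Let $j$ be the inclusion of the open subscheme where the first Witt component $\xi_0$ is invertible. Then $\Mloc_\eK$ is the normalization of $\B$ in the covering defined by $g\mu(\xi)$.
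\end{para}

\begin{para}
For the rest of \S2 we take $n=1$, and write $u$ for $\xi$. Besides $\B=\A^1\times\bar G$, we consider
\begin{align*}
\T&=\A^1\times\bar G\times\bar G, & \Phi(u,g_1,g_2)&=g_1\mu(u)g_2,\\
X_g&=\A^1\times U^-, & \Phi(u,y)&=g\mu(u)y\qquad(g\in\bar G(k)).
\end{align*}
We embed $\B$ in $\T$ by $g_2=1$, and $X_g$ by $(g_1,g_2)=(g,y)$. On each of these schemes, $j$ denotes the inclusion of the locus $u\neq0$.
\end{para}

\begin{lemma}\label{slice}
The formation of $Rj_*\Ll$ and of $R\Psi(\Ll)$ commutes with restriction from $\T$ to $\B$ and to $X_g$. The normalizations of $\B$, $\T$ and $X_g$ in the coverings defined by $\Phi$ are related, at corresponding points, by smooth maps and universal homeomorphisms.
\end{lemma}

\begin{proof}
Consider the maps over $\A^1$
\begin{align*}
\B\times\bar G&\to\T, & (u,g',c)&\mapsto(u,\ c^{-1}g',\ \varphi(c)),\\
X_g\times\bar G\times P^+&\to\T, & (u,y,c,b)&\mapsto(u,\ c^{-1}g\,\mu(u)b^{-1}\mu(u)^{-1},\ by\varphi(c)).
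\end{align*}
The first is a universal homeomorphism. The second is \'etale, because $d\varphi=0$ and $P^+\times U^-\to\bar G$ is an open immersion. By \ref{coverings}, in both cases the pullback of the covering from $\T$ is isomorphic to the pullback of the covering from the first factor. The lemma follows by smooth base change, restricting to $c=b=1$.
\end{proof}

\subsection{Cones over Deligne--Lusztig varieties}

In this subsection we work over $k$.

\begin{lemma}\label{zip}
Let $P$ be either $P^+$ or $P^-$, and let $g\in\bar G(k)$. There are $c\in\bar G(k)$ and $b\in P^-(k)$ such that $\varphi(c)\in P(k)$, the elements $\varphi(c)$ and $b$ have the same component in $M$, and $c^{-1}gb$ normalizes $T$.
\end{lemma}

\begin{proof}
The pairs $(c,b)$ form the group of an algebraic zip datum whose isogeny is the Frobenius. Such a datum is orbitally finite, and each orbit contains a representative of an element of the Weyl group \cite[\S7]{PWZ}.
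\end{proof}

\begin{para}\label{action}
Suppose that $g$ normalizes $T$. The endomorphism $\nu\mapsto\varphi\circ(g\nu g^{-1})$ of $X_*(T)$ has the form $p\theta^{-1}$, where $\theta$ is an automorphism of the root datum of some finite order $e$. Set
\[
N=p^e-1,\qquad \nu=\sum_{i=0}^{e-1}p^{e-i}\theta^i\mu,\qquad \lambda=g(p^{-1}\theta\nu)g^{-1}.
\]
Then $\lambda$ is a cocharacter, $\varphi\circ\lambda=\nu$, and $\nu-g^{-1}\lambda g=N\mu$. Hence
\begin{equation}\label{equivariance}
\lambda(t)^{-1}\cdot g\mu(u)y\cdot\varphi(\lambda(t))=g\,\mu(t^Nu)\,\nu(t)^{-1}y\nu(t).
\end{equation}
So the action $t\cdot(u,y)=(t^Nu,\nu(t)^{-1}y\nu(t))$ of $\Gm$ on $X_g$ lifts to the covering.

For a root $\alpha$, the integers $\langle\alpha,\theta^i\mu\rangle$ lie in $\{-1,0,1\}$. Since $p^m>p^{m-1}+\dots+p$, the sign of $\langle\alpha,\nu\rangle$ is that of the first of them which is non-zero. In particular $\langle\alpha,\nu\rangle<0$ for the roots of $U^-$. Thus \emph{all the weights of $\Gm$ on $X_g$ are positive}.

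We will use the contraction lemma \cite{Sp}: if $\mathcal F$ is an equivariant constructible complex on a vector space $X$ on which $\Gm$ acts with positive weights, then $R\Gamma(X,\mathcal F)\cong\mathcal F_0$.
\end{para}

\begin{prop}\label{cone}
Suppose that $g$ normalizes $T$. The normalization of $X_g$ in its covering is a union of weighted cones, whose vertices are the points over the origin, and whose fibre over $u=1$ is $Y_g/\bar\eK$. The invariants of wild inertia in the stalk of $R\Psi(\Ll)$ at the origin are isomorphic to $R\Gamma(Y_g/\bar\eK)$.
\end{prop}

\begin{proof}
The first statement follows from \ref{action}. For $m$ prime to $p$, let $X^{(m)}$ be the base change of $X_g$ by $u=v^{Nm}$, and let $I^{(m)}$ be the inertia group of $k(\!(v)\!)$. The $m$-th power of our action lifts to $X^{(m)}$, with weight $1$ on $v$. It identifies the locus $v\neq0$ with $\Gm\times U^-$, and its covering with $\Gm\times Y_g/\bar\eK$. The contraction lemma for $Rj_*\Ll$ on $X^{(m)}$ gives
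\[
R\Gamma(\Gm\times Y_g/\bar\eK)\cong R\Gamma(I^{(m)},R\Psi(\Ll)_0).
\]
Now take the direct limit over $m$.
\end{proof}

\begin{lemma}\label{lusztig}
With the notation of \ref{action}, set $V=U^-_\nu$ and $V'=V\cap M$. Then
\[
\{h\in\bar G:h\varphi(h)^{-1}\in gV\}\cong V'\times Y_g .
\]
The left side is the Deligne--Lusztig variety of the parabolic $gP_\nu^-g^{-1}$, whose Levi subgroup $gM_\nu g^{-1}$ is stable under the Frobenius ${\rm Ad}(g)\circ\varphi$.
\end{lemma}

\begin{proof}
By the computation of signs in \ref{action}, $V=V'U^-$, and $M_\nu$ is the common centralizer of the $\theta^i\mu$. This gives the last assertion.

On $M$, conjugation by $\nu$ and by $g^{-1}\lambda g$ agree. So $gV'g^{-1}\subset U_\lambda^-$ and $\varphi(gV'g^{-1})\subset V$. The map
\[
V'\times U^-\to V,\qquad (v',y)\mapsto v'^{-1}y\,\varphi(gv'g^{-1})
\]
commutes with conjugation by $\nu^{-1}$, which has positive weights, and its differential at the origin is bijective. It is therefore an isomorphism. Hence $(v',h)\mapsto gv'^{-1}g^{-1}h$ is the required isomorphism.
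\end{proof}

\subsection{The trace of Frobenius}

\begin{prop}\label{localtrace}
For $g\in\Gg(\Oo)$, the semi-simple trace of Frobenius on the stalk of $R\Psi(\Ll)$ at the point $(0,g)$ of $\B$ is $(z_\mu*f_\eK)(g\mu(p))$.
\end{prop}

\begin{proof}
Let $\phi(g_1,g_2)$ be the semi-simple trace on $R\Psi(\Ll)$ at $(0,g_1,g_2)\in\T(\F_q)$. The trace on $Rj_*\Ll$ at this point is then $(1-q)\phi(g_1,g_2)$. By Lemma \ref{slice}, it is enough to check the two conditions of Proposition \ref{characterize}, with $f=f_\eK$.

For $b\in U^+(\F_q)$, the automorphism $(u,g_1,g_2)\mapsto(u,g_1\mu(u)b^{-1}\mu(u)^{-1},bg_2)$ of $\T$ preserves $\Phi$. At $u=0$ it sends $(g_1,g_2)$ to $(g_1,bg_2)$. This gives (1).

Both sides of (2) are unchanged by $(g_1,g_2)\mapsto(c^{-1}g_1,g_2\varphi(c))$ for $c\in\bar G(\F_q)$. So we may assume that $g_2=1$. We claim that
\begin{equation}\label{vanishing}
R\Gamma_c(X_{g_1,k},Rj_*\Ll)=0 .
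\end{equation}
Let $c$ and $b$ be given by Lemma \ref{zip} for $g_1$ and $P=P^-$. Write $\varphi(c)=my_1$ and $b=m\exp(\eta)$, with $m\in M$ and $y_1\in U^-$. Then
\[
c^{-1}\cdot g_1\mu(u)y\cdot\varphi(c)=(c^{-1}g_1b)\,\mu(u)\,\exp(-u\eta)(m^{-1}ym)y_1 .
\]
So $X_{g_1}$ and $X_{c^{-1}g_1b}$ are isomorphic over $\A^1_k$, together with their coverings, and in proving the claim we may assume that $g_1$ normalizes $T$. Then $R\Gamma(X_{g_1,k},j_!\Ll)=0$ by the contraction lemma. Since $\Ll$ is self-dual, (\ref{vanishing}) follows by Poincar\'e duality.

The trace of Frobenius on $\Ll$ is $f_\eK\circ\Phi$. By the Lefschetz trace formula and Lemma \ref{slice}, (\ref{vanishing}) gives
\[
\sum_{a,y}f_\eK(g_1\mu(a)y)+(1-q)\sum_y\phi(g_1,y)=0,
\]
which is (2).
\end{proof}

\section{Deformations of Breuil--Kisin--Fargues modules}

\subsection{The deformation space}

\begin{para}\label{BKF}
We return to arbitrary $n$. Let $R$ be an integral perfectoid $W(\kappa_E)$-algebra, and $\xi$ a generator of the kernel of $\theta:W(R^\flat)\to R$. By a \emph{module of type $\mu$} over $R$ we mean a $\Gg$-torsor $\mathcal P$ over $W(R^\flat)$, with an isomorphism $\varphi^*\mathcal P[1/\xi]\cong\mathcal P[1/\xi]$ which \'etale locally has the form $\Phi=g\mu(\xi)$, with $g$ a point of $\Gg$. Bases in which it has this form are called \emph{normal}. They are the sections of a smooth scheme over $W(R^\flat)$. A change of basis $c$ replaces $\Phi$ by $c^{-1}\Phi\varphi(c)$, and it preserves normality exactly when $\mu(\xi)\varphi(c)\mu(\xi)^{-1}$ is integral.

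Over the generic fibre, the solutions of $h\varphi(h)^{-1}=\Phi$ in the Witt vectors of the tilt form a $\Gg(\Z_p)$-torsor, the \emph{\'etale realization} of $\mathcal P$. Its quotient by $\eK$ is the covering defined by $\Phi$ modulo $p^n$, in the sense of \ref{coverings}.
\end{para}

\begin{para}\label{def}
Let $\kappa$ be $\F_q$ or $k$, and let $g\in\Gg(W(\kappa))$. We work with $v$-sheaves on affinoid perfectoid spaces $\Spa(A,A^+)$ over $\kappa$, as in \cite{Sc4}. Set
\[
\fa(A,A^+)=\bigcup\nolimits_\varpi[\varpi]W(A^+),\qquad
\widehat\Gg(A,A^+)=\ker\big(\Gg(W(A^+))\to\Gg(W(A^+)/\fa)\big),
\]
where $\varpi$ runs over pseudo-uniformizers. Formal coordinates on $\Gg$ at the identity give an isomorphism of sheaves $\widehat\Gg\cong\fa^{\dim G}$. We define $\widehat P^+$ in the same way.

Let $\Def_g$ be the $v$-sheaf which classifies an untilt, a module of type $\mu$ over it, and an isomorphism of the reduction of this module modulo $\fa$ with the constant module given by $g\mu(p)$. These objects have no automorphisms, and $\Def_g$ is the formal completion of an integral local Shimura variety at its base point; see \cite{Gl} and \cite[\S3]{PR1}. By \cite[Thm.~5.3.5]{It}, it is represented by the universal deformation ring of the prismatic display with matrix $g$, which is a power series ring in $d$ variables over $W(\kappa)$.

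So the generic fibre $D$ of $\Def_g$ is an open polydisc over $W(\kappa)[1/p]$. Let $D_\eK\to D$ be the covering given by the \'etale realization.
\end{para}

\subsection{Comparison with the local model}

We call a map of small $v$-sheaves $Y\to Z$ an \emph{$\fa$-bundle} if, $v$-locally on $Z$, it is isomorphic to a projection $Z\times\fa^m\to Z$.

\begin{lemma}\label{acyclic}
Let $Y\to Z$ be an $\fa$-bundle, and $\mathcal F$ a locally constant sheaf of finite $\Z/\ell^r$-modules on $Z$. Then $R\Gamma(Z,\mathcal F)\cong R\Gamma(Y,\mathcal F)$.
\end{lemma}

\begin{proof}
By descent, we may assume that $Z$ is affinoid perfectoid, with pseudo-uniformizer $\varpi$, and that $Y=Z\times\fa^m$. Then $Y$ is the increasing union of the subsheaves $Y_i$ of tuples divisible by $[\varpi^{1/p^i}]$, so $R\Gamma(Y,\mathcal F)=R\varprojlim_iR\Gamma(Y_i,\mathcal F)$. Teichm\"uller expansion identifies $Y_i$ with a countable product of closed discs over $Z$. Closed discs are acyclic, and cohomology commutes with limits of affinoid perfectoid spaces \cite[\S14]{Sc4}. Hence $R\Gamma(Y_i,\mathcal F)=R\Gamma(Z,\mathcal F)$ for all $i$.
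\end{proof}

\begin{para}
Let $\widetilde D$ be the sheaf of pairs $(\xi,g')\in(p+\fa)\times\widehat\Gg g$ such that $\xi_0$ is invertible in $A$. Let $D^\flat$ be the tube of the point $(p,g)$ of $\B$, that is, the locus $\xi_0\neq0$ in $\Spd\widehat\Oo_{\B,(p,g)}$. This is an open polydisc over $\kappa(\!(\xi_0)\!)$. We have maps
\begin{equation}\label{corr}
D\longleftarrow\widetilde D\longrightarrow D^\flat .
\end{equation}
The left one sends $(\xi,g')$ to the untilt $W(A^+)/\xi$ and the module with Frobenius $g'\mu(\xi)$. The right one is reduction modulo $p^n$. Let $D^\flat_\eK\to D^\flat$ be the covering of \ref{coverings}. By \ref{BKF}, the coverings $D_\eK$ and $D_\eK^\flat$ have the same pullback $\widetilde D_\eK$ to $\widetilde D$.
\end{para}

\begin{prop}\label{bundles}
Let $D'$ be the sheaf which classifies a point of $D$ and a generator $\xi\in p+\fa$ of $\ker\theta$. Then $\widetilde D\to D'$, $D'\to D$ and $\widetilde D\to D^\flat$ are $\fa$-bundles.
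\end{prop}

\begin{proof}
Any generator of $\ker\theta$ has the form $[\xi_0]+p\epsilon$, with $\epsilon$ a unit and $\xi_0$ topologically nilpotent. Dividing by $\epsilon$ gives a generator in $p+\fa$. As $W(A^+)/\fa$ has no $p$-torsion, $D'\to D$ is a torsor under $1+\fa$.

By smoothness, the normal basis modulo $\fa$ of a point of $D'$ lifts to a normal basis, and $\widetilde D\to D'$ classifies these lifts. Since deformations have no automorphisms, this map is a torsor under the group of $c\in\widehat\Gg$ with $\mu(\xi)\varphi(c)\mu(\xi)^{-1}\in\widehat\Gg$. Decomposing $\varphi(c)$ in the big cell, this condition says that
\begin{equation}\label{displaygroup}
\varphi(c)=b\exp(\xi\eta),\qquad b\in\widehat P^+,\quad\eta\in\fa\otimes\mathfrak u^- .
\end{equation}
As $\varphi$ is bijective on $\widehat\Gg$, this group is isomorphic, as a sheaf, to $\fa^{\dim G}$.

Finally, Teichm\"uller expansion gives $\fa=W_n(A^{\circ\circ})\times p^n\fa$ as sheaves of sets, and the last claim follows.
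\end{proof}

\begin{para}\label{consequences}
By Lemma \ref{acyclic}, (\ref{corr}) induces an isomorphism
\begin{equation}\label{arith}
R\Gamma(D_k,\Ll)\cong R\Gamma(D^\flat_k,\Ll),
\end{equation}
where the subscript denotes base change from $\kappa$ to $k$. It commutes with ${\rm Gal}(k/\kappa)$. In degree $0$, the lemma shows that the maps
\begin{equation}\label{pizero}
\pi_0(D_{\eK,k})\longleftarrow\pi_0(\widetilde D_{\eK,k})\longrightarrow\pi_0(D^\flat_{\eK,k})
\end{equation}
are bijective.

Let $C$ be a completed algebraic closure of $K_0=W(k)[1/p]$, and choose a system $p^\flat\in C^\flat$ of $p$-power roots of $p$. Then $C^\flat$ is a completed algebraic closure of $k(\!(u)\!)$, with $u=p^\flat$. The fibre of $D'$ over $\xi=p-[p^\flat]$ is $D_C$. The fibre of $D^\flat$ is the tube $]g[$ of $g$ in $L^n\Gg$ over $C^\flat$. The fibre of $\widetilde D$ is an $\fa$-bundle over both, so
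\begin{equation}\label{geom}
R\Gamma(D_C,\Ll)\cong R\Gamma(\,]g[\,,\Ll).
\end{equation}
This commutes with the absolute Galois group of $K_0(p^{1/p^\infty})$, which is that of $k(\!(u)\!)$.
\end{para}

\subsection{Ramification}

The covering depends on $\xi$ only modulo $p^n$. We use this to move the untilt without changing the cohomology. The estimate at the end of the proof is in the spirit of \cite{Co}.

\begin{prop}\label{ramification}
For $s>n-1$, the ramification group $I^s$ of $K_0$ acts trivially on $H^i(D_C,\Ll)$.
\end{prop}

\begin{proof}
We may take $\kappa=k$. The closed polydiscs $D_r\subset D$ have finite cohomology groups \cite{Hu}, so $H^i(D_C,\Ll)=\varprojlim_rH^i(D_{r,C},\Ll)$. Fix $r$, and let $\mathcal V$ be the local system on $\Spd K_0$ given by $H^i(D_{r,C},\Ll)$. It becomes constant over a finite Galois extension $L\subset C$ of $K_0$. Let $\gamma\in H^i(D_C,\Ll)$, and let $\tau\neq1$ be an element of ${\rm Gal}(L/K_0)^s$. We must show that $\tau$ fixes the image of $\gamma$ in $H^i(D_{r,C},\Ll)$.

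Let $\pi$ be a uniformizer of $L$, with Eisenstein polynomial $f$, and let $w\in\Oo_{C^\flat}$ be a system of $p$-power roots of $\pi$. Then $\xi^0=(p/f(0))f([w])$ lies in $p+\fa$, and generates the kernel of $W(\Oo_{C^\flat})\to\Oo_C$. Let
\[
\Omega\subset\Spd K_0\times_k\Spa C^\flat
\]
be the locus of untilts in which $\theta(\xi^0)/p^n$ is topologically nilpotent. It contains the point $C$.

\smallskip
\emph{Step 1. The class $\gamma$ extends to $D\times_{\Spd K_0}\Omega$.}
Let $\Xi=\xi^0+p^n\fa$, a sheaf over $\Spa C^\flat$. Each $\xi\in\Xi$ defines an untilt in $\Omega$. The fibre of $\Xi\to\Omega$ over an untilt consists of the $a\in\fa$ with $\theta(a)=-\theta(\xi^0)/p^n$. Now $\theta$ maps $\fa$ onto the topologically nilpotent elements, with kernel $(\ker\theta)\cdot\fa$. So $\Xi\to\Omega$ is an $\fa$-bundle. By Proposition \ref{bundles}, so is $\Xi\times\widehat\Gg g\to D\times_{\Spd K_0}\Xi$. Hence
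\[
R\Gamma(D\times_{\Spd K_0}\Omega,\Ll)\cong R\Gamma(\Xi\times\widehat\Gg g,\Ll).
\]
All elements of $\Xi$ are congruent modulo $p^n$, so the sheaf $\Ll$ on the right is pulled back from $(\widehat\Gg g)_{C^\flat}$. By Lemma \ref{acyclic}, restriction to $\xi=\xi^0$ is an isomorphism onto $R\Gamma(D_C,\Ll)$. This proves the claim. In particular, the image of $\gamma$ extends to a section of $\mathcal V$ over $\Omega$.

\smallskip
\emph{Step 2.}
Let $v_L$ be the normalized valuation of $L$, and set $m=v_L(\tau\pi-\pi)\geq2$. Let $\mathbb B$ be the perfectoid closed unit disc over $C^\flat$, with coordinate $y$. The primitive element $\pi-[w]+\pi^m[y]$ of the ramified Witt vectors defines a map
\[
\mathbb B\to\Spd L\times_k\Spa C^\flat .
\]
Its image contains the untilt $C$ with the given embedding of $L$, for $y=0$. It also contains $C$ with the embedding twisted by $\tau$, for $y^\sharp=(\pi-\tau\pi)/(\tau\pi)^m$.

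On $\mathbb B$ we have $|w^\sharp-\pi|\leq|\pi|^m$. Therefore
\[
|f(w^\sharp)|\leq\prod_{\sigma\in{\rm Gal}(L/K_0)}\max(|\pi|^m,|\sigma\pi-\pi|)=|p|^{1+\varphi_{L/K_0}(m-1)},
\]
where $\varphi_{L/K_0}$ is the Herbrand function \cite[IV, \S3, Lem.~3]{Se}. By the choice of $\tau$, we have $\varphi_{L/K_0}(m-1)\geq s>n-1$. So $\mathbb B$ maps into $\Omega$.

The pullback of $\mathcal V$ to $\mathbb B$ is constant, and $\mathbb B$ is connected. So the section of Step 1 has the same value at the two points above, which says that $\tau$ fixes the image of $\gamma$.
\end{proof}

\section{Shimura varieties and local models}

\subsection{Integral models}

\begin{para}\label{inputs}
We return to the notation of the introduction. By definition \cite{MY}, the $p$-adic completion of $\SSh$ has a formally \'etale map to the stack ${\rm BT}^{\Gg,\mu}_\infty$ of \cite{GM}, whose \'etale realization is the tower of level structures at $p$. We use the following consequences.
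\begin{enumerate}
\item A point of $\SSh$ with values in an integral perfectoid ring gives, functorially, a module of type $\mu$. Its \'etale realization modulo $\eK$ is the pullback of $\Sh_{\eK\eK^p}(G,X)$.
\item Let $x\in\SSh(\kappa)$, with $\kappa=\F_q$ or $k$. It has a normal basis (by Lang's theorem if $\kappa$ is finite); let $g$ be the matrix. The complete local ring of $\SSh_{W(\kappa)}$ at $x$ is the universal deformation ring of \ref{def}, so it represents $\Def_g$; see also \cite{IKY}.
\item The map from $\SSh_k$ to the stack of $n$-truncated $(\Gg,\mu)$-displays is smooth. Indeed, it is the composite of a smooth map to ${\rm BT}^{\Gg,\mu}_n$ \cite{MY} and a gerbe \cite{Lau}. This stack is the quotient of $L^n\Gg$ by the group of truncated changes of normal basis. Over a perfect ring, the module with matrix $g$ corresponds to the point $\varphi(g)$.
\end{enumerate}
\end{para}

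\begin{para}\label{stalks}
Let $x$ and $g$ be as in \ref{inputs}(2). Then $D$ is the tube of $x$, and $D_\eK$ is the union of the tubes of the points of $\SSh_\eK$ over $x$. The cohomology of a tube is the stalk of $Rj_*$, where $j$ is the inclusion of the generic fibre, and its geometric cohomology is the stalk of the nearby cycles \cite[\S3]{Be}. The same applies to $\B$, regarded as a scheme over $\kappa[\xi_0]$.

In particular, for $\kappa=k$, (\ref{pizero}) gives a bijection
\[
\beta_{x,g}:\{x'\in\SSh_\eK(k)\text{ over }x\}\xrightarrow{\ \sim\ }\{\text{points of }\Mbar_\eK(k)\text{ over }g\}.
\]
It is characterized as follows: it matches the two specializations of any $C^\flat$-point of $\widetilde D_\eK$.
\end{para}

\subsection{The local model diagram}

\begin{proof}[Proof of Theorem \ref{thmA}]
Part (2) is (\ref{geom}), by \ref{stalks}.

Let $Z_1$ and $Z_2$ be the two sides of the isomorphism in (1). The maps $\beta_{x,g}$ define a bijection $\beta:Z_1(k)\to Z_2(k)$ over $S(k)$. It is enough to find a closed perfect subscheme $\Gamma\subset Z_1\times_{S^\pf}Z_2$ such that $\Gamma(k)$ is the graph of $\beta$. Indeed, the projections from $\Gamma$ are then integral maps between perfections of $k$-schemes of finite type, and they are bijective on $k$-points. So they are universal homeomorphisms of perfect schemes, and hence isomorphisms.

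The existence of $\Gamma$ is local on $S$. We may therefore assume that $S$ lifts to a formal scheme $\Spf R$ which is smooth over the completion of $\SSh_{W(k)}$, and \'etale over a formal torus with coordinates $t_i$. Let $R_\infty$ be the $p$-adic completion of $R[p^{1/p^\infty},t_i^{1/p^\infty}]$. It is perfectoid, and $\Spec(R_\infty/p)_{\rm red}=S^\pf$. Set $\xi=p-[p^\flat]$. The ring $W(R_\infty^\flat)$ is henselian along the kernel of its map to $W(\Oo(S^\pf))$. So our normal basis lifts to a normal basis over $R_\infty$. Let $\tilde g$ be its matrix.

Let $R'$ be the integral closure of $R_\infty$ in the pullback of $\Sh_{\eK\eK^p}(G,X)$ to $R_\infty[1/p]$. By the tilting equivalence \cite{Sc3} and \ref{inputs}(1), its tilt $R'^\flat$ is integrally closed in the covering of $R_\infty^\flat[1/p^\flat]$ defined by $\tilde g\mu(\xi)$. So $(\xi,\tilde g)$ lifts to a map $\Spec R'^\flat\to\Mloc_\eK$. We also have a map $\Spec R'\to\SSh_\eK$. Since $R'/p=R'^\flat/p^\flat$, these give a map
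\[
Z=\Spec(R'/p)_{\rm red}\longrightarrow Z_1\times_{S^\pf}Z_2 .
\]
As $Z$ is integral over $S^\pf$, its image $\Gamma$ is closed. It surjects onto $Z_1$, because $k$-points of $\SSh_\eK\times_\SSh\Spec R$ lift to $\Oo_C$-points by flatness, and these lift to $R'$.

It remains to show that $\Gamma(k)$ is contained in the graph of $\beta$. A point of $\Gamma(k)$ lifts to $Z(k)$. The ring $R'$ is the completion of a union of finite, torsion free $R$-algebras, so by going down it lifts further to a map $s:R'\to\Oo_C$. Let $x\in\SSh(k)$ be the specialization of $s$, and $g_x$ its matrix.

The module at $s$ has two normal bases: the one with matrix $\tilde g(s)$, and one given by a point of $\widetilde D$ over $(s,\xi)\in D'$. They agree modulo $W(\mathfrak m)$, where $\mathfrak m\subset\Oo_{C^\flat}$ is the maximal ideal. So they differ by an element $c$ as in (\ref{displaygroup}), except that the coordinates of $b$ and $\eta$ lie in $W(\mathfrak m)$ instead of $\fa$. Since $W(\mathfrak m)=\fa+p^nW(\mathfrak m)$, we can change the point of $\widetilde D$ so that the two bases, and their matrices, agree modulo $p^n$. Then $s$ defines a point of $\widetilde D_\eK$ whose two specializations are the components of our point of $\Gamma(k)$. By \ref{stalks}, these correspond under $\beta$.

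For the last assertion of (1), form the fibre product of $\SSh_k$ and $L^n\Gg$ over the stack of truncated displays. By \ref{inputs}(3), it is smooth over both factors, and it surjects onto $\SSh_k$. Let $S$ be the disjoint union of the members of a finite affine open cover of it. Over the affine scheme $S^\pf$, the tautological truncated normal basis lifts to a normal basis, and its matrix $g:S^\pf\to(L^n\Gg)_k^\pf$ is perfectly smooth. We take $\widetilde S_\eK=Z_1\cong Z_2$.
\end{proof}

\subsection{Nearby cycles}

\begin{proof}[Proof of Theorem \ref{thmB}]
As $E/\Q_p$ is unramified, this follows from Proposition \ref{ramification} and \ref{stalks}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Change a normal basis at $x$ by $c$, where $\varphi(c)=b\exp(p\eta)$, with $b\in P^+(W(k))$ and $\eta\in W(k)\otimes\mathfrak u^-$. Modulo $p$, this replaces the matrix $g$ by $c^{-1}gm\exp(\eta)$, where $m$ is the Levi component of $b$. By Lemma \ref{zip} with $P=P^+$, we can therefore arrange that the reduction of the matrix normalizes $T$.

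Now (1) is Lemma \ref{lusztig}, and (2) follows from Lemma \ref{slice} and Proposition \ref{cone}. By Theorem \ref{thmB} with $n=1$, wild inertia acts trivially on the cohomology of the left side of (\ref{geom}). As (\ref{geom}) is equivariant, the wild inertia group of $k(\!(u)\!)$ acts trivially on the cohomology of $R\Psi(\Ll)_g$. So (3) follows from Theorem \ref{thmA}(2), Lemma \ref{slice} and Proposition \ref{cone}.
\end{proof}

\begin{para}
Let $n$ be arbitrary, and let $x\in\SSh(\F_q)$ have matrix $g$. The trace of Frobenius on the cohomology of inertia is $1-q$ times the semi-simple trace. So (\ref{arith}) and \ref{stalks} give
\begin{equation}\label{sstrace}
\sum_{x'\in\SSh_\eK(\F_q),\ x'\mapsto x}\Tr^{ss}(\Frob_{x'},R\Psi_{x'}^{\SSh_\eK})
=\frac{1}{1-q}\,\Tr\big(\Frob,(Rj_*\Ll)_{(p,g)}\big).
\end{equation}
The right side is the semi-simple trace at $(p,g)\in\B(\F_q)$ on the nearby cycles of $\Ll$ for the function $\xi_0$.
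\end{para}

\begin{proof}[Proof of Theorem \ref{thmD}]
The first formula follows from (\ref{sstrace}) with $n=1$, and Proposition \ref{localtrace}.

Suppose that $\bar\eK=H(\F_p)$, and let $g'\in\bar G(\F_q)$. By Lang's theorem for $H$, the map $h\bar\eK\mapsto hH$ is a Galois equivariant bijection from the solutions of $h\varphi(h)^{-1}=g'$ in $\bar G/\bar\eK$ to the cosets $cH$ with $c^{-1}g'\varphi(c)\in H$. Hence
\[
f_\eK(g')=\sum_{c\in\bar G(\F_q)/H(\F_q)}1_{H(\F_q)}(c^{-1}g'\varphi(c)).
\]
Convolution by $z_\mu$ commutes with translations, so this gives the second formula.
\end{proof}

\end{document}
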